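\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\FillRad}{FillRad}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Small manifolds without short closed geodesics]{Wide geodesic loops and small manifolds without short closed geodesics.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked whether every closed Riemannian $n$-manifold carries a closed geodesic of length at most $c(n)\vol^{1/n}$. We show that the answer is negative for every $n\ge 4$, and that for $n\ge 10$ it is negative even for simply connected manifolds.

Rotman proved that such a bound does hold for geodesic loops whose angle is within $\epsilon$ of $\pi$, with a constant that depends on $\epsilon$. Our examples show that this dependence cannot be removed. We also reduce it. With $A=1+2/\sin\frac{\epsilon}{2}$, the shortest such loop has length at most $2(n-1)Ad$, where $d$ is the diameter, and at most $8A^{n-1}\FillRad\le 8nA^{n-1}\vol^{1/n}$.
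\end{abstract}

\maketitle

\section*{Introduction}

Let $M^n$, $n\geq 2$, be a closed connected Riemannian manifold of diameter $d$, and let $l(M^n)$ be the length of its shortest non-trivial closed geodesic. In [G] M. Gromov proved that $l(M^n)\le c(n)\vol(M^n)^{1/n}$ when $M^n$ is essential, and asked whether the topological hypothesis can be dropped. C. B. Croke [C] settled the case of $S^2$, so the answer is positive for all surfaces. For $n\ge3$ the question has remained open, as has its analogue for the diameter (see [LMR], [B] for recent accounts). Two related statements are known to fail. Reeb flows satisfy no such inequality (see [ABHS], [Sa]), and a $3$-sphere of small volume and diameter need not have a sweepout by short loops (see [AC]).

Curvature-free bounds do exist for other objects, such as geodesic loops (S. Sabourau, [S]) and stationary geodesic flowers (R. Rotman, [R1]; see also [B]). The result that comes nearest to closed geodesics concerns loops with a wide angle.

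\begin{Def}
A geodesic loop is a unit speed geodesic $\gamma:[0,T]\to M^n$ with $T>0$ and $\gamma(0)=\gamma(T)$. Its angle $\theta$ is the angle between $\dot\gamma(0)$ and $-\dot\gamma(T)$. Its defect is
$$D=|\dot\gamma(T)-\dot\gamma(0)|=2\sin\tfrac{\pi-\theta}{2}.$$
We denote by $l_\epsilon(M^n)$ the least length of a geodesic loop with $\theta\ge\pi-\epsilon$. Thus $l_\epsilon\le l_0=l$.
\end{Def}

Put $a_\epsilon=\lceil 1/\sin\frac\epsilon2\rceil+1$, and let $q$ be the least index with $\pi_q(M^n)\neq0$. Rotman [R2] proved that
$$l_\epsilon\le 2\,q!\,a_\epsilon^{\,q}\,d,\qquad l_\epsilon\le 2\,(n+1)!^2\,a_\epsilon^{(n+1)^3}\FillRad M^n .$$
Here the filling radius satisfies $\FillRad M^n\le n\vol(M^n)^{1/n}$, by A. Nabutovsky's refinement [N] of the inequality in [G]. By compactness $l_\epsilon\to l$ as $\epsilon\to0$. Gromov's question therefore asks exactly whether Rotman's volume bound can be made independent of $\epsilon$. Our main result is that it cannot.

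\begin{Thm}\label{TheoremA}
For every $n\ge4$ there exist a closed manifold $M^n$, constants $c,C>0$, and smooth Riemannian metrics $g_\delta$ on $M^n$, $0<\delta\le1$, such that
$$\vol(g_\delta)\le C\delta,\qquad \FillRad(g_\delta)\le C\delta,\qquad l(g_\delta)\ge l_{c\delta}(g_\delta)\ge c .$$
In particular, there is no constant $c(n)$ for which $l\le c(n)\vol^{1/n}$ holds on all closed Riemannian $n$-manifolds.
\end{Thm}

These manifolds have infinite fundamental groups, but that is not necessary.

\begin{Thm}\label{TheoremB}
(a) For every $n\ge10$ there is a closed simply connected $n$-manifold that admits metrics with $l\ge1$ and arbitrarily small volume.

(b) For every $n\ge5$ the sphere $S^n$ admits metrics with $l\ge1$ in which all balls of radius $1$ have arbitrarily small volume. Consequently $l/\FillRad$ is unbounded on $S^n$.
\end{Thm}

In the other direction, we improve both estimates of [R2].

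\begin{Thm}\label{TheoremC}
Let $0<\epsilon<\pi$ and $A=1+2/\sin\frac\epsilon2$.

(a) If $\pi_q(M^n)\ne0$ and $q\ge2$, then $l_\epsilon(M^n)\le 2(q-1)Ad$. Moreover, every $M^n$ satisfies $l_\epsilon(M^n)\le2(n-1)Ad$.

(b) $l_\epsilon(M^n)\le 8A^{n-1}\FillRad M^n\le 8nA^{n-1}\vol(M^n)^{1/n}$.
\end{Thm}

So for $n\ge4$ the best constant in the filling radius bound grows at least like $\epsilon^{-1}$ and at most like $\epsilon^{-(n-1)}$. We do not determine the exact rate. Nor do we decide Gromov's question for $n=3$ or for the total volume of spheres, and the diameter question for closed geodesics remains open. Unlike [R2], we do not claim that the loops in Theorem \ref{TheoremC} are petals of stationary flowers.

The following example explains the idea behind Theorem \ref{TheoremA}.

\medskip
{\bf Example.} Over each point $z=x+iy$ of the hyperbolic plane place the flat torus $\mathbb C/(\mathbb Z+z\mathbb Z)$, rescaled to have area $\delta^2$. Its closed geodesics have lengths $\delta|j+kz|/\sqrt y$, where $(j,k)\in\mathbb Z^2\setminus\{0\}$. None of these functions of $z$ has a critical point, since each of them decreases towards the ideal point $-j/k$. Thus no closed geodesic of a fiber is a geodesic of the total space. Sums of these functions, however, do have critical points. For instance, over $z=i$ there is a stationary figure $8$ of length $2\delta$. This is how short flowers can exist in the absence of short closed geodesics.

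\medskip
The family in the example is invariant under $SL_2(\mathbb Z)$. We divide by a subgroup of finite index, and close each cusp by collapsing the circle that shrinks there. Metrics with small flat torus fibers are familiar from the collapsing theory of J. Cheeger and Gromov [CG] and from elliptic fibrations (see [GW]). The new point is that they can be closed up without creating short closed geodesics. For Theorem \ref{TheoremB}(b) we use instead a two-parameter family of Cheeger deformations [Ch] of a round sphere.

Theorem \ref{TheoremC} rests on one observation: if there are no short wide loops, then short loops can be shortened while their base points move with bounded speed. Part (a) combines this with an idea of Nabutovsky and Rotman [NR], who showed that controlled contractions of short based loops yield short sweepouts. Part (b) combines it with Gromov's extension argument from [G], which is also used in [R2].

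\section{The proof of Theorem \ref{TheoremA}.}

In this section $c$ and $C$ denote positive constants that may change from line to line. They depend neither on $\delta$ nor on the geodesic under consideration. We first construct a $4$-manifold $N$.

Let $\mathbb H=\{z=x+iy:\ y>0\}$, and let $(u,w)$ be coordinates on $T^2=\mathbb R^2/\mathbb Z^2$. A matrix $(m_{ij})\in SL_2(\mathbb Z)$ acts on $\mathbb H\times T^2$ by
$$(z,u,w)\mapsto\Big(\frac{m_{11}z+m_{12}}{m_{21}z+m_{22}},\ m_{11}u-m_{12}w,\ -m_{21}u+m_{22}w\Big).$$
This map divides $du+z\,dw$ by $m_{21}z+m_{22}$, and divides $y$ by $|m_{21}z+m_{22}|^2$. Hence it preserves the metric
\begin{equation}\label{model}
\frac{dx^2+dy^2}{y^2}+\frac{\delta^2}{y}\,|du+z\,dw|^2 .
\end{equation}
Distinct translates of the horoball $\{y>1\}$ are disjoint. The stabilizer of this horoball is generated by $(x,u,w)\mapsto(x+1,u-w,w)$ and $(u,w)\mapsto(-u,-w)$. It therefore preserves every metric of the form
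\begin{equation}\label{cusp}
\kappa(y)^2(dx^2+dy^2)+a(y)^2(du+x\,dw)^2+b(y)^2dw^2 .
\end{equation}
The metric (\ref{model}) is the case $\kappa=1/y$, $a=\delta y^{-1/2}$, $b=\delta y^{1/2}$.

Fix the following smooth functions, all independent of $\delta$.
\begin{itemize}
\item $\kappa>0$ on $[1,8]$, with $\kappa=1/y$ near $1$ and $\kappa=1$ on $[2,8]$.
\item $\chi$ non-increasing, with $\chi=1$ on $(-\infty,3]$ and $\chi=0$ on $[4,\infty)$.
\item $\phi$ non-decreasing, with $\phi=y$ on $[1,5]$ and $\phi=9$ on $[6,8]$.
\item $\psi$ odd on $\mathbb R$ and concave on $[0,\infty)$, with $\psi'(0)=1$, and equal to a constant $\psi_\infty$ on $[0.1,\infty)$. Then $0\le\psi'\le1$ and $\psi_\infty\le0.1$.
\item $a_0$ with $a_0'<0$ on $[1,8]$, $a_0=y^{-1/2}-\psi_\infty$ on $[1,7]$, and $a_0=8-y$ on $[7.9,8]$.
\end{itemize}
Put $\rho=8-y$ and $k=2\pi/\delta-1$. Define $a$ and $b>0$ on $[1,8]$ by
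$$a=\delta\big(a_0(y)+\psi(k\rho)\big),\qquad \frac{\delta^2}{b^2}=\frac{\delta^2+(1-\delta^2)\chi(y)}{\phi(y)} .$$
These functions have the following properties.
\begin{itemize}
\item[(P1)] $a=\delta y^{-1/2}$ for $y\le7$. Everywhere $a\le\delta$ and $a'\le-c\delta$.
\item[(P2)] $b=\delta y^{1/2}$ for $y\le3$, $b\ge2$ for $y\ge4$, and $b=3$ for $y\ge6$. Everywhere $\delta\le\delta\sqrt\phi\le b\le3$.
\item[(P3)] $b'/b\ge\frac1{10}$ for $y\le5$. Everywhere $0\le\delta^2b'/b^3\le C$.
\item[(P4)] $a$ and $b$ are non-decreasing in $\delta$.
\end{itemize}
Only the statement about $a$ in (P4) needs a comment. By the concavity of $\psi$,
$$\partial_\delta a=a_0+\psi(k\rho)-(k+1)\rho\,\psi'(k\rho)\ge a_0-\rho\,\psi'(k\rho).$$
The right side is non-negative, because $a_0=\rho$ wherever $\psi'(k\rho)\ne0$.

Over $\{1<y<8\}$ replace (\ref{model}) by (\ref{cusp}) with these $\kappa,a,b$. Delete the part over $\{y>8\}$, and collapse each $u$-circle over $\{y=8\}$ to a point. Do the same equivariantly in all translates of the horoball. Finally, divide by the group $\Gamma\subset SL_2(\mathbb Z)$ of matrices congruent to the identity modulo $3$. This group has finite index and acts freely on $\mathbb H$. The result is a closed orientable $4$-manifold $N$ with a metric $g_\delta$.

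Near the collapsed circles the smooth coordinates are $(\rho e^{2\pi iu},x,w)$. There $a$ is a smooth odd function of $\rho$, and its derivative at $0$ is $\delta(1+k)=2\pi$. Hence $d\rho^2+a^2du^2$, $a^2du$ and $a^2$ are smooth on the disc. So $g_\delta$ is a smooth metric. It depends smoothly on $\delta$, and by (P4) it is non-decreasing in $\delta$. The metric $g_B$ of the base, given by the first term of (\ref{model}) or (\ref{cusp}), does not depend on $\delta$.

We call the part of $N$ over the complement of the translates of $\{y>3\}$ the {\it core}. In each cusp we call $\{2\le y\le7\}$ the {\it neck} and $\{y\ge6\}$ the {\it cap}.

\begin{Lem}\label{Lemmadefect}
There are $T_0,c>0$ such that, for all $\delta\in(0,1]$, every geodesic loop in $(N,g_\delta)$ of length $T\le T_0$ has defect $D\ge c\delta$.
\end{Lem}

\begin{proof}
We take $T_0\le\frac14$, and will decrease it several times, independently of $\delta$. The loop $\gamma$ lies entirely in the core, in a neck, or in a cap. For small $T_0$ its projection to the base is contractible. So we may lift $\gamma$ to a loop in the space that was divided by $\Gamma$, and then $z(T)=z(0)$. The fields $\partial_u$ and $\partial_w$ are Killing, so the momenta $\mu=g_\delta(\dot\gamma,\partial_u)$ and $\nu=g_\delta(\dot\gamma,\partial_w)$ are constant.

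Let $V(z)$ be the squared norm of the covector $\mu\,du+\nu\,dw$ on the fiber over $z$. Away from the collapsed circles, Hamilton's equations give
\begin{equation}\label{reduced}
\nabla_t\dot z=-\tfrac12\nabla V,\qquad |\dot z|^2+V=1,\qquad \mu\dot u+\nu\dot w=V,
\end{equation}
where norms and derivatives refer to $g_B$. For $y\ge2$ put $P=\mu/a$ and $Q=(\nu-x\mu)/b$. Then $V=P^2+Q^2$, and
\begin{equation}\label{neck}
\dot u+x\dot w=\frac Pa,\qquad \dot w=\frac Qb,\qquad \ddot x=\mu\dot w=\frac ab\,PQ,\qquad \ddot y=\frac{a'}{a}P^2+\frac{b'}{b}Q^2 .
\end{equation}
We write $\Delta u,\Delta w\in\mathbb Z$ for the increments of $u$ and $w$ along the loop.

Suppose that $\gamma$ lies in the core or in a neck. If $\Delta u=\Delta w=0$, then integrating the last equation of (\ref{reduced}) gives $V\equiv0$. So $z(t)$ is a geodesic loop of $g_B$, which is impossible for small $T_0$. Thus $(\Delta u,\Delta w)\ne0$, and in particular $(\mu,\nu)\neq0$. It follows that $\gamma$ is not contractible in the union of the core and the necks. On this compact set $g_\delta\ge\delta^2g_1$, by (P1) and (P2). Therefore $T\ge c\delta$.

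For such a loop it is now enough to find a function $f(z)$ with
\begin{equation}\label{convex}
|\nabla f(z(0))|\le C,\qquad (f\circ z)''\ge c .
\end{equation}
Indeed, (\ref{convex}) gives $cT\le df\big(\dot z(T)-\dot z(0)\big)\le CD$, and so $D\ge c\delta$.

\smallskip
{\bf Case 1: the loop lies in the core.} Here $V=\delta^{-2}e^{\beta}$, where $\beta=\log(|\nu-\mu z|^2/y)$. Up to an additive constant, $\beta$ is a Busemann function of the hyperbolic plane, so $d\beta$ vanishes nowhere. The form $d\beta$ depends only on $[\mu:\nu]\in\mathbb RP^1$, and we can choose the lift so that $z(0)$ lies in a fixed compact set. By compactness, $c\le|\nabla\beta|\le C$ and $|\Hess\beta|\le C$ along the loop.

Let $r$ be the $g_B$-distance from $z(0)$. For small $T_0$ we have $\Hess r^2\ge g_B$ on $\{r\le T_0\}$. So there is a constant $K$ such that $f=-\beta+Kr^2$ satisfies $\Hess f\ge g_B$ along the loop. After decreasing $T_0$ again,
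$$\langle\nabla f,-\nabla\beta\rangle\ge|\nabla\beta|^2-2KT_0|\nabla\beta|\ge c .$$
Since $\nabla_t\dot z=-\frac V2\nabla\beta$, we get $(f\circ z)''\ge|\dot z|^2+cV$. As $|\dot z|^2+V=1$, this proves (\ref{convex}).

\smallskip
{\bf Case 2: the loop lies in a neck, and $Q$ vanishes at some time.} Then $|\nu-x\mu|\le T|\mu|$ along the whole loop, that is, $|Q|\le T\frac ab|P|$. Since $a\le\delta\le b$, (\ref{neck}) and (P3) give
$$|Q|\le|P|,\qquad |\ddot x|\le TP^2,\qquad 0\le\frac{b'}bQ^2\le CT^2P^2 .$$
In the neck $a'/a=-\frac1{2y}\in[-\frac14,-\frac1{14}]$. Hence $-P^2\le\ddot y\le-P^2/20$ for small $T_0$. For $f=-y+|z-z(0)|^2$ we obtain
$$(f\circ z)''=2|\dot z|^2-\ddot y+2\langle z-z(0),\ddot z\rangle\ge2|\dot z|^2+\big(\tfrac1{20}-4T\big)P^2 .$$
Since $|\dot z|^2+2P^2\ge1$, this proves (\ref{convex}) for small $T_0$.

\smallskip
{\bf Case 3: the loop lies in a neck, and $Q$ never vanishes.} Now $\dot w$ has constant sign, so $|\Delta w|\ge1$. This has two consequences. First, $T\ge\int b|\dot w|\,dt\ge\min_\gamma b$. By (P2) the loop meets $\{y<4\}$. So it stays in $\{y\le5\}$, where $b'/b\ge\frac1{10}$. Second,
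$$D\ge|\dot x(T)-\dot x(0)|=|\mu\,\Delta w|\ge|\mu|\ge\delta|P|/\sqrt7 .$$
If $|P|\ge\frac1{40}$ at some time, we are done. Otherwise take $f=y+|z-z(0)|^2$. We have $1+2(y-y(0))\in[\frac12,\frac32]$ and $|\ddot x|\le|P|$. Therefore
$$(f\circ z)''\ge2|\dot z|^2+\tfrac1{20}Q^2-\tfrac38P^2-\tfrac12|P|\ge\tfrac1{20}-|P|\ge\tfrac1{40},$$
and (\ref{convex}) holds again.

\smallskip
{\bf Case 4: the loop lies in a cap.} Here $b=3$, so $\Delta w=0$ and $\zeta=x+3iw$ traces a closed curve in $\mathbb C$. By (\ref{neck}), $\ddot\zeta=-\frac{i\mu}3\dot\zeta$. By continuity this equation also holds for geodesics that meet $\{\rho=0\}$. Thus $\dot\zeta$ rotates with angular speed $|\mu|/3$, and $|\mu|\le a\le1$. As $T<1$, the curve $\zeta$ can close up only if it is constant.

So $\gamma$ lies in a disc $\{x,w=\mathrm{const}\}$ with the metric $d\rho^2+a^2du^2$, and $Q=0$. If $\mu=0$, then $\gamma$ runs along a diameter of this disc and is not a loop. Hence $\mu\ne0$. Then $\gamma$ avoids the center, $\dot u=P/a$ has constant sign, and $|\Delta u|\ge1$. By (\ref{neck}) and (P1),
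$$\ddot\rho=|a'|\,|P|\,|\dot u|\ge c\delta\,|P|\,|\dot u| .$$
The function $\dot\rho$ is increasing, vanishes somewhere, and has total increment at most $D$. Therefore $|\dot\rho|\le D$. We may assume $D\le\frac12$, and then $|P|=(1-\dot\rho^2)^{1/2}\ge\frac12$. Integrating the last display gives $D\ge c\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremA}]
Let $n=4$ and $M=N$. Since $\pi-\theta\ge D$, Lemma \ref{Lemmadefect} gives $l_{c\delta}(g_\delta)\ge c$ for a suitable $c$. The fibers have area $\delta^2$ in the core and $ab\le3\delta$ in the cusps. The area of the base is fixed, so $\vol(g_\delta)\le C\delta$.

If a closed $n$-manifold has a continuous map to an $(n-1)$-dimensional polyhedron with all fibers of diameter at most $W$, then its filling radius is at most $W/2$ (see [G], Appendix 1). Collapse every torus fiber in the core, and every $u$-circle outside the core. The quotient is a compact surface with mapping cylinders of projections $T^2\to S^1$ attached along its boundary. This is a $3$-dimensional polyhedron, and the collapsed sets have diameter at most $C\delta$. Hence $\FillRad(g_\delta)\le C\delta$.

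For $n\ge5$ take the Riemannian product of $(N,g_\delta)$ with the unit sphere $S^{n-4}$. A geodesic loop shorter than $2\pi$ is constant in the second factor, so the lower bound persists. The volume bound is clear. For the filling radius, multiply the above map by the identity of $S^{n-4}$.
\end{proof}

\section{The proof of Theorem \ref{TheoremB}.}

For part (a) we use two factors, each of which stays thin while the other is inflated and filled in.

\begin{proof}[Proof of Theorem \ref{TheoremB}(a)]
Let $Y_1=N\sqcup N$ and $Y_2=N\times S^{n-9}$, with the metrics $g^1_\delta$ and $g^2_\delta$ from Section 1. They bound $N\times[0,1]$ and $N\times B^{n-8}$, where $B^j$ is the $j$-ball. These fillings are orientable and have dimension at least $5$. Surgery on interior circles turns them into compact simply connected manifolds $W_1,W_2$ with $\partial W_i=Y_i$. Put
$$M^n=(W_1\times Y_2)\ \cup\ ([0,5]\times Y_1\times Y_2)\ \cup\ (Y_1\times W_2).$$
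Thus $M^n$ is obtained from $W_1\times Y_2$ by attaching two copies of $N\times W_2$, each along the connected set $N\times Y_2$. The group $\pi_1(Y_2)$ dies in $W_2$, and each copy of $\pi_1(N)$ dies in $W_1$. By van Kampen's theorem $M^n$ is simply connected.

Fix a metric $h_i$ on $W_i$ that is a product near the boundary and restricts there to $g^i_1$. Let $\delta_1(t)$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $\delta$ on $[2,5]$. Let $\delta_2(t)=\delta_1(5-t)$. Give the three pieces the metrics
$$h_1+g^2_\delta,\qquad dt^2+G_t,\qquad g^1_\delta+h_2,\qquad\text{where }G_t=g^1_{\delta_1(t)}+g^2_{\delta_2(t)} .$$
Everywhere at least one factor has parameter $\delta$, so the volume is at most $C\delta$.

Let $\gamma$ be a closed geodesic of length less than $1$. If it meets $W_1\times Y_2$, then it lies in the Riemannian product of $(Y_2,g^2_\delta)$ with the compact manifold $W_1\cup([0,1]\times Y_1)$, whose metric does not depend on $\delta$. One of its two projections is a non-trivial closed geodesic, so its length is at least $c$. The same argument applies if it meets $Y_1\times W_2$.

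Otherwise $\gamma$ lies in $\{0\le t\le3\}$ or in $\{2\le t\le5\}$. By (P4), $G_t$ is monotone in $t$ on each of these intervals. Hence $\ddot t=\frac12(\partial_tG_t)(\dot\gamma,\dot\gamma)$ does not change sign, and the periodic function $t$ is constant along $\gamma$. So $\gamma$ is a closed geodesic of one of the product metrics $G_t$, and its length is at least $c$ by Section 1. It remains to rescale and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremB}(b)]
Let $h$ be the round metric on the unit sphere $S^{n-2}\subset\mathbb C^2\times\mathbb R^{n-5}$. Let $K_1,K_2$ be the Killing fields that rotate the two complex coordinates. For a covector $\xi$ put $p=\xi(K_1)+i\xi(K_2)$. The two fields are orthogonal and have length at most $1$, so $|p|\le|\xi|$.

Let $\lambda>0$ be large, and let $\chi$ be as in Section 1. Choose a smooth function $\omega(r)$ with $\omega=0$ for $r\le2$, $\omega'>25\lambda|\chi'|$ for $r>2$, and $\omega(3)\ge\lambda$. For $z\in\mathbb C$ with $r=|z|\le6$, define a metric $h_z$ on $S^{n-2}$ by its dual quadratic form
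$$h_z^*(\xi)=(1+\omega(r))\,|\xi|^2+\lambda\,\chi(r)\,|\bar p-zp|^2 .$$
On $\{r\le6\}\times S^{n-2}$ take the metric $R^2|dz|^2+h_z$, where $R=\max\{10,\sqrt\lambda\}$.

For $r\ge4$ this metric has the form $dt^2+f(t)^2d\vartheta^2+\sigma(t)^2h$, where $t=Rr$, $\vartheta=\arg z$, $f=t$ and $\sigma'<0$. Extend $f$ and $\sigma$ beyond $t=6R$, keeping $0\le f'\le1$ and $\sigma'<0$, up to a value $t_1$ near which $f$ is constant and $\sigma=t_1-t$. This gives a smooth metric on
$$(B^2\times S^{n-2})\cup(S^1\times B^{n-1})=S^n .$$

Suppose that there is a unit speed closed geodesic of length less than $1$. Along a geodesic in $\{r\le6\}$, the fiber component $\xi$ of the momentum satisfies $|\xi|\le1$, the number $p$ is constant, and $R^2\ddot z=-\frac12\nabla_zh_z^*(\xi)$. If $p\ne0$, then $|\bar p-zp|=|p|\,|z-z_0|$, where $z_0=\bar p/p$ lies on the unit circle. The geodesic lies in one of the following three regions.

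\smallskip
{\bf Case 1: $r\le2$.} Here $\ddot z=-\lambda R^{-2}|p|^2(z-z_0)$ if $p\ne0$, and $\ddot z=0$ if $p=0$. A non-constant periodic solution has period at least $2\pi$. So $z$ is constant and $\bar p-zp=0$. The term $\lambda|\bar p-zp|^2$ then has zero differential along the orbit. Hence the orbit is a unit speed geodesic of $h$, and its length is at least $2\pi$, a contradiction.

\smallskip
{\bf Case 2: $\frac32\le r\le5$.} The angle between $z$ and $z-z_0$ is at most $\arcsin\frac23<\frac\pi4$. Also $|\bar p-zp|\le5|\xi|$ wherever $\chi'\neq0$. It follows that $\partial_eh_z^*(\xi)\ge0$ for every unit vector $e$ at an angle of at most $\frac\pi4$ from $z$. The inequality is strict if $r>2$ and $\xi\ne0$.

Since $z$ moves by less than $\frac1{10}$, an open set of directions $e$ satisfies the angle condition at all times. For these $e$ the function $\langle z,e\rangle$ is concave and periodic. So $z$ is constant, and $\xi\neq0$. The strict inequality now forces $r\le2$, which was excluded in Case 1.

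\smallskip
{\bf Case 3: $t\ge4R$.} The quantity $f^2\dot\vartheta$ is constant, and the geodesic is too short to go around the $\vartheta$-circle. So $\vartheta$ is constant. At a minimum of $t$ we then have $\dot t=0$ and $\ddot t=\sigma'/\sigma<0$, which is absurd.

\smallskip
Thus $l\ge1$. We turn to the volume. The quadratic form $p\mapsto|\bar p-zp|^2$ has an eigenvalue $(1+r)^2\ge1$. So for $r\le3$ we have $h_z^*(\xi)\ge|\xi|^2+\lambda\,\xi(K)^2$, where $K=\cos\alpha\,K_1+\sin\alpha\,K_2$ for some $\alpha$ depending on $z$. Hence
$$\vol(S^{n-2},h_z)\le\int_{S^{n-2}}\big(1+\lambda\min\{|K_1|^2,|K_2|^2\}\big)^{-1/2}\,d\!\vol_h ,$$
and the right side tends to $0$ as $\lambda\to\infty$. All the remaining fibers have metric at most $h/\lambda$. A unit ball of $S^n$ projects into a unit ball of the two-dimensional base, whose area is bounded independently of $\lambda$. So the volumes of unit balls tend to $0$ uniformly.

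Finally, L. Guth [Gu] proved that there is $c_n>0$ with the following property: if all balls of some radius $\tau$ in $M^n$ have volume less than $c_n\tau^n$, then $\FillRad M^n\le\tau$. Applying this to each fixed $\tau\le1$, we see that the filling radius tends to $0$ as $\lambda\to\infty$.
\end{proof}

\section{The proof of Theorem \ref{TheoremC}.}

Put $s=\sin\frac\epsilon2$, so that $A=1+2/s$. By a {\it path} we mean a $1$-Lipschitz map $\gamma:[0,|\gamma|]\to M^n$. The number $|\gamma|\ge0$ is its {\it duration}, and a path of duration $0$ is {\it trivial}. Two paths are close if their durations are close and their linear reparametrizations by $[0,1]$ are uniformly close. Concatenation $*$ and reversal $\gamma\mapsto\bar\gamma$ are continuous, and durations add under concatenation.

\begin{Lem}\label{Lemmacontract}
Let $L<l_\epsilon(M^n)$.

(1) Every loop $\gamma$ with $|\gamma|\le L$ contracts, with its base point fixed, to a trivial loop through loops of duration at most $|\gamma|/s$.

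(2) Any two paths $\beta_0,\beta_1$ with the same endpoints and with $|\beta_0|+|\beta_1|\le L$ are homotopic, with endpoints fixed, through paths of duration at most $(|\beta_0|+|\beta_1|)/s+|\beta_1|$.

These homotopies depend continuously on $\gamma$ and on $(\beta_0,\beta_1)$ respectively.
\end{Lem}

\begin{proof}
Choose $L'\in(L,l_\epsilon)$, and then $m\geq 3$ such that $L'/\sqrt m$ is less than the injectivity radius. For a cyclic $m$-tuple $x=(x_0,\dots,x_{m-1})$ of points of $M^n$ put
$$F(x)=\Big(m\sum_i \mathrm{dist}(x_i,x_{i+1})^2\Big)^{1/2}.$$
If $F(x)<L'$, then $x$ determines a unit speed geodesic polygon $\Pi(x)$, based at $x_0$, with $|\Pi(x)|\le F(x)$. Given $\gamma$, put $x_i=\gamma(i|\gamma|/m)$. Then $F(x)\le|\gamma|$. Replacing a growing initial part of each of the $m$ arcs by the minimal geodesic deforms $\gamma$ to $\Pi(x)$, and never increases the duration. It remains to contract the polygons.

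The function $F$ is smooth on $\{0<F<L'\}$. We claim that this set carries a smooth vector field $X=(X_0,\dots,X_{m-1})$ with
$$dF(X)=-1,\qquad |X_0|<\frac1{2s}.$$
By a partition of unity, it suffices to find such a vector at each point. If $\nabla_{x_i}F\ne0$ for some $i\ne0$, we move only $x_i$. Otherwise $\Pi(x)$ is a geodesic loop of length $F(x)<l_\epsilon$, divided into equal arcs. By the first variation formula, $|\nabla_{x_0}F|$ equals its defect, which exceeds $2s$. In this case we move only $x_0$.

The flow line $x(t)$ exists for $0\le t<F(x)$, and $F(x(t))=F(x)-t$. The point $x_0(t)$ moves with speed at most $\frac1{2s}$, and all $x_i(t)$ lie within $F(x)-t$ of it. Hence $x(t)$ converges to a constant tuple as $t\to F(x)$, at a uniform rate. So $(x,\tau)\mapsto x(\tau F(x))$ extends continuously to $\{F\le L\}\times[0,1]$.

Let $\alpha_t$ be the path $v\mapsto x_0(2sv)$, $0\le v\le\frac t{2s}$. The loop $\alpha_t*\Pi(x(t))*\bar\alpha_t$ is based at $x_0$, and its duration is at most $t/s+F(x)-t\le F(x)/s$. At $t=F(x)$ it equals $\alpha_t*\bar\alpha_t$, which we retract along itself. This proves (1).

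For (2), deform $\beta_0$ to $\beta_0*\bar\beta_1*\beta_1$, and apply (1) to the loop $\beta_0*\bar\beta_1$.
\end{proof}

With a slightly different constant, part (a) can now be deduced from [NR]. We include a direct argument, whose first step is taken from that paper.

\begin{proof}[Proof of Theorem \ref{TheoremC}(a)]
If $\pi_1(M^n)\ne0$, then $l\le2d$. Otherwise $\pi_q(M^n)\neq0$ for some $2\le q\le n$. So the second assertion follows from the first.

Suppose that the first assertion fails, and choose $W>Ad$ with $2(q-1)W<l_\epsilon$. A non-zero element of $\pi_q(M^n,o)$ gives a non-contractible smooth family of loops $\gamma_z:[0,1]\to M^n$, $z\in S^{q-1}$, based at $o$.

We claim that, for $z$ near any given $z_0$, there are paths $\sigma(z,t)$ from $o$ to $\gamma_z(t)$ that are continuous in $(z,t)$, have duration at most $W$, and are trivial for $t=0$ and $t=1$. Divide $\gamma_{z_0}$ into arcs $e_j$ of length less than $\eta$. Join $o$ to the division points by minimal geodesics $\beta_j$; the first and the last of these are trivial. While $t$ crosses the $j$-th subinterval, first prolong $\beta_j$ to $\beta_j*e_j$, and then deform this path to $\beta_{j+1}$ by Lemma \ref{Lemmacontract}(2). The endpoint stays on $e_j$. So for $z$ near $z_0$ we can append a minimal geodesic of length less than $2\eta$ that leads to $\gamma_z(t)$. The durations are at most $(2d+\eta)/s+d+2\eta$. For small $\eta$ this proves the claim.

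Since $S^{q-1}$ has dimension $q-1$, it can be covered by $q$ open sets $U_1,\dots,U_q$, each a disjoint union of arbitrarily small open sets. We thus have a family $\sigma_i(z,t)$ as above over each $U_i$. Take a partition of unity $\varphi_i$ with supports in $U_i$. Take continuous functions $\chi_i:S^{q-1}\to[0,1]$, supported in $U_i$ and equal to $1$ on the support of $\varphi_i$. Put $t_0=0$ and $t_i=\varphi_1(z)+\dots+\varphi_i(z)$.

For $v\in[0,1]$ let $\sigma_i^v(z,t)$ be the final part of $\sigma_i(z,t)$ of duration $v|\sigma_i(z,t)|$. Replace the arc $\gamma_z|_{[t_{i-1},t_i]}$ by the following three curves in succession: the reverse of $\sigma_i^v(z,t_{i-1})$; the curve traced by the initial point of $\sigma_i^v(z,t)$ for $t\in[t_{i-1},t_i]$; and $\sigma_i^v(z,t_i)$. Let $v$ grow from $0$ to $\chi_i(z)$. For $z\notin U_i$ the arc is a point, and we leave it alone. Doing this for all $i$ gives a homotopy of our family of based loops.

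At the end of the homotopy each middle curve is constant, because either $v=1$ or $t_{i-1}=t_i$. After discarding these constant curves, every loop consists of $2q$ paths of duration at most $W$, of which the first and the last are trivial. Its duration is thus at most $2(q-1)W<l_\epsilon$. By Lemma \ref{Lemmacontract}(1) the family is contractible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremC}(b)]
The second inequality is that of [N]. Suppose that the first one fails, and choose $r>r'>\FillRad M^n$ with $8A^{n-1}r<l_\epsilon$.

By the definition of the filling radius, there is a finite $(n+1)$-dimensional simplicial complex $P\supset M^n$ with two properties. The fundamental class $[M^n]$ vanishes in $P$ (with $\mathbb Z_2$ coefficients if $M^n$ is not orientable). Also, the Kuratowski embedding $M^n\to L^\infty(M^n)$ extends to a map of $P$ into the $r'$-neighborhood of its image.

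Subdivide $P$ finely, and send each vertex $v$ to a point $f(v)\in M^n$ nearest to its image. Then $f$ fixes the vertices of $M^n$, and it sends adjacent vertices to points at distance at most $2r$. We may assume that the simplices of $M^n$ have diameter at most $\eta$, where $\eta<2r$ is as small as we wish. Define
$$\ell_1=2r,\qquad \ell_k=\frac{2\ell_{k-1}+\ell_1}{s}+\ell_{k-1}+\ell_1 .$$
Then $\ell_k+\ell_1\le A(\ell_{k-1}+\ell_1)$, and so $\ell_k+\ell_1\le2A^{k-1}\ell_1$. In particular,
\begin{equation}\label{budget}
2\ell_k+\ell_1\le8A^{n-1}r<l_\epsilon\qquad\text{for }k\le n .
\end{equation}

Order the vertices of $P$. For a simplex $\sigma=[v_0,\dots,v_k]$ with $v_0<\dots<v_k$, write $\sigma'=[v_1,\dots,v_k]$. By induction on $k$ we construct a continuous family of paths $c_\sigma(y)$, $y\in\sigma'$, that lead from $f(v_0)$ to $f(y)$ and have duration at most $\ell_k$. This family will extend the families of those faces of $\sigma$ that contain $v_0$. We then extend $f$ to $\sigma$ by mapping each segment $[v_0,y]$ to the path $c_\sigma(y)$, parametrized linearly. For $k=1$ we use a minimal geodesic.

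Let $2\le k\le n+1$. The paths $c_\sigma(y)$ are already given for $y\in\partial\sigma'$, and have duration at most $\ell_{k-1}$. There is also a second family $\beta(y)$, defined on all of $\sigma'$. It consists of the path assigned to $[v_0,v_1]$, followed by the initial part of a path of $c_{\sigma'}$ that corresponds to the segment $[v_1,y]$. Its durations are at most $\ell_1+\ell_{k-1}$.

By (\ref{budget}) and Lemma \ref{Lemmacontract}(2), the two families are homotopic over $\partial\sigma'$, with endpoints fixed, through paths of duration at most $\ell_k-\ell_1$. Place this homotopy in a thin collar of $\partial\sigma'$, and place the family $\beta$ on the slightly smaller simplex inside the collar. If the collar is thin enough, the path assigned to $y$ now ends within $\eta$ of $f(y)$, and it ends exactly at $f(y)$ when $y\in\partial\sigma'$. Appending the minimal geodesic to $f(y)$ gives $c_\sigma(y)$. This completes the induction.

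We have obtained a map $f:P\to M^n$. On the simplices of $M^n$ the same estimates hold with $\eta$ in place of $\ell_1$. So $f$ moves the points of $M^n$ by at most $(2A^{n-1}+1)\eta$. For small $\eta$ the restriction of $f$ to $M^n$ is therefore homotopic to the identity. This is impossible, because $[M^n]$ vanishes in $P$.
\end{proof}

\end{document}
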